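\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbb H}
\newcommand{\BB}{\mathcal B}
\newcommand{\HS}{\mathcal{HS}}
\newcommand{\XX}{\mathcal X}
\newcommand{\SLt}{\widetilde{PSL_2(\R)}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}
\title{Finiteness of $3$-manifolds associated with\\ mappings of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

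\begin{abstract}
We remove the hypothesis on the degree from the finiteness theorems of
Boileau--Rubinstein--Wang and Liu. Let $G$ be a finitely presented group.
We show that an epimorphism from $G$ to the group of a compact, orientable,
aspherical 3-manifold, other than a closed $Nil$ or $\SLt$ manifold, is
carried by a Dehn extension of a submanifold whose pieces lie in a finite
set depending only on $G$. The gluings need not be finite in number, but
they become so once circles are added over the JSJ-tori and the Seifert
pieces. This gives finitely many geometric models for the epimorphisms from
$G$ to all orientable aspherical targets except $Sol$ manifolds. It follows
that, outside the geometries $Nil$ and $\SLt$, only finitely many closed
aspherical 3-manifolds receive a homomorphism from $G$ which is non-zero on
third rational homology.
\end{abstract}

\section{Introduction}

A closed orientable 3-manifold $M$ is said to \emph{dominate} another one,
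$N$, when some map $M\to N$ has non-zero degree. Much of the work on this
relation goes back to Y.~Rong, who asked whether a fixed $M$ has only
finitely many targets of degree one \cite[Problem 3.100]{Ki}. Geometric
targets were treated in \cite{So}, \cite{WZ} and \cite{BBW}. For the other
targets, Boileau, Rubinstein and Wang split the problem into the finiteness
of JSJ-pieces and the finiteness of gluing, and they solved the first part
\cite[Theorem 1.1]{BRW}: outside the geometries $\mathbb S^3$, $Nil$ and
$\SLt$, only finitely many JSJ-pieces occur in the irreducible manifolds
dominated by $M$. Y.~Liu \cite{L2} solved the second part, so these
manifolds are themselves finite in number.

Both statements fail for maps of degree zero. For instance,
$(S^1\times S^2)\#(S^1\times S^2)$ maps $\pi_1$-surjectively to every
orientable manifold of Heegaard genus two. These maps, however, only use a
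graph in the target, which suggests the following question.

\medskip\noindent{\bf Question 1.} \emph{For maps of arbitrary degree, does
finiteness hold for the part of the target which the map really uses?}

\medskip
This is a geometric form of a question of Agol and Liu
\cite[Question 10.1]{AL}.

\medskip\noindent{\bf Question 2.} \emph{Can the homomorphisms from a
finitely generated group to all 3-manifold groups be described uniformly?}

\medskip
Agol and Liu introduced Dehn extensions, and they showed that a
homomorphism from a finitely presented group factors through one when the
target has a very short geodesic or a singular fiber of very large order.
Factorization theorems were then proved for torsion-free Kleinian targets
of bounded covolume \cite{L1} and for Fuchsian targets \cite{Lia}. Groves,
Hull and Liang \cite[Theorem A]{GHL} proved that every finitely generated
group is a quotient of a finitely presented group which has the same
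homomorphisms to all 3-manifold groups. So in Question 2 it is enough to
consider finitely presented groups.

We need some terminology; see \cite{AFW} for general facts on 3-manifolds,
including geometrization. All 3-manifolds are orientable, and
JSJ-decompositions are taken along tori. Let $G$ be a finitely presented
group of rank $r$, and let $F_r$ be the free group of rank $r$.

\begin{itemize}
\item Let $p:X\to N$ be a map from a finite complex with components
$X_1,\dots,X_k$, $k\ge0$. A homomorphism $\phi:G\to\pi_1N$ is
\emph{carried} by $X$ if it factors as
$$G\longrightarrow \pi_1X_1*\dots*\pi_1X_k*F_r\longrightarrow\pi_1N,$$
where on each $\pi_1X_i$ the second arrow is induced by $p$, up to
conjugacy.

\item Let $L$ be a link, possibly empty, in a compact 3-manifold $N_0$. The
\emph{Dehn extension} of $N_0$ along $L$ with denominator $m$ is obtained
from the exterior of $L$ by dividing each torus around $L$ by the rotation
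of order $m$ along its meridian. Collapsing the meridians gives a
projection to $N_0$.
\end{itemize}

Our first result is the finiteness of JSJ-pieces with no assumption on the
degree.

\begin{Theorem}[Finiteness of JSJ-pieces]\label{pieces}
For every finitely presented group $G$ there are integers $m,n\ge1$ and a
finite set $\HS(G)$ of compact 3-manifolds with the following property. Let
$N$ be a compact aspherical 3-manifold which is not a closed $Nil$ or
$\SLt$ manifold, and let $\phi:G\to\pi_1N$ have image of finite index. Then
$N$ has at most $n$ JSJ-pieces, and there are a compact submanifold
$N_0\subset N$ and a link $L\subset N_0$ such that:
\begin{enumerate}
\item the exterior of $L$ in $N_0$ meets each JSJ-piece of $N$ in a member
of $\HS(G)$;
\item $\phi$ is carried by the Dehn extension of $N_0$ along $L$ with
denominator $m$.
\end{enumerate}
\end{Theorem}

Here $N_0$ and the members of $\HS(G)$ may be disconnected or empty. The
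condition on the image is only a normalization, since one can replace $N$
by an aspherical compact core of the covering which corresponds to
$\phi(G)$.

Dehn extensions do not control the gluing of the pieces, and abelian groups
of higher rank have to appear (Example \ref{example}). We therefore use a
more general operation. Given a Seifert submanifold $W$ of $N_0$ with
oriented fibers, take the circle bundle over $W$, with a section over
$\partial W$, whose relative Euler class is dual to $m$ times the fiber.
Replace $W$ by this bundle, attached along the section. For a solid torus
this is a Dehn extension, up to homotopy. Doing this along several Seifert
manifolds, which may overlap, gives a \emph{toral extension} $X\to N_0$
(Definition \ref{toral}). Its point preimages are tori.

\begin{Theorem}[Finiteness of gluing]\label{gluing}
For every finitely presented group $G$ there is a finite set $\XX(G)$ of
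finite complexes with the following property. Let $N$ be a compact
aspherical 3-manifold which is not a closed $Sol$ manifold, and let
$\phi:G\to\pi_1N$ have image of finite index. Then $\phi$ is carried by a
toral extension $X$ of a compact submanifold $N_0\subset N$, such that $X$
is homotopy equivalent to a member of $\XX(G)$. The projection $X\to N_0$
is a homeomorphism outside a regular neighborhood of a link, of the
JSJ-tori and of the Seifert pieces of $N$.
\end{Theorem}

Together these theorems answer Question 1, except for the gluing of $Sol$
manifolds. Outside $Nil$ and $\SLt$, a map of non-zero degree allows no
extension, and we obtain:

\begin{Corollary}\label{degree}
Let $G$ be a finitely presented group. Outside the geometries $Nil$ and
$\SLt$, only finitely many closed aspherical 3-manifolds $N$ admit a
homomorphism $G\to\pi_1N$ which is non-zero on $H_3(\,\cdot\,;\Q)$.
\end{Corollary}

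The case $G=\pi_1M$ contains \cite[Theorem 1.1]{BRW} and
\cite[Theorem 1.1]{L2}, neither of which is used in the proof. The general
case is not a formal consequence of them, because $H_3(G;\Q)$ can have
infinite dimension. Towards Question 2 we obtain:

\begin{Corollary}\label{all}
For every finitely presented group $G$ there is a finite set of groups such
that each homomorphism from $G$ to the group of a compact orientable
3-manifold $N$ factors through one of them. Each of these groups is a free
product of finitely many factors, which are finitely generated virtually
metabelian groups or fundamental groups of toral extensions. On a factor of
the second kind, the map to $\pi_1N$ is induced, up to conjugacy, by the
projection to a submanifold of a covering of a prime summand of $N$.
\end{Corollary}

Several ideas in the proofs come from earlier work. Bounding the area of a
straightened presentation complex is due to Cooper \cite{Co}. Combining
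this with relative cycles with bounded coefficients is due to White
\cite{Wh} and Agol--Liu \cite{AL}, and Liu \cite{L2} applied it to gluings
in non-zero degree. Our markings play the role of the gluing patterns of
\cite{BRW}. The main new point is that the classes which such cycles fail
to detect serve as Euler classes of an extension to which the map lifts,
and that this extension remembers the unbounded part of the gluing only
modulo $m$.

Section \ref{straight} contains the basic estimate, and Section
\ref{extensions} defines toral extensions. Theorems \ref{pieces} and
\ref{gluing} are proved in Sections \ref{secpieces} and \ref{secgluing},
and the corollaries in Section \ref{applications}.

\begin{Remark}
We do not give geometric models for spherical or $Sol$ targets; this is the
reason for the virtually metabelian factors in Corollary \ref{all}. Nor do
we parametrize the homomorphisms from $G$ to each of the finitely many
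models.
\end{Remark}

\section{Straight maps and vanishing classes}\label{straight}

From now on $K$ is a finite connected simplicial 2-complex with fundamental
group $G$ and with $t\ge1$ triangles. The words \emph{bounded} and
\emph{finitely many} refer to bounds which depend only on $K$. We put
$$\beta=4\pi t\cdot3^{4t+2}$$
and fix $R$ with $\pi(\cosh R-1)>\beta$. The intersection form of an
oriented torus is denoted by $\Delta$.

In this section $N$ is compact and aspherical, $\Pi=\pi_1N$ is not
virtually solvable, and $\phi:G\to\Pi$ has image of finite index.

\subsection{Geometric pieces}

There is a finite union $\Sigma\subset\inte N$ of disjoint
$\pi_1$-injective tori and Klein bottles with the following properties.
Each component of $\inte N\setminus\Sigma$, called a \emph{piece}, is
either a complete geometrically finite hyperbolic manifold whose cusps have
rank two, or a Seifert manifold over a hyperbolic orbifold of finite area.
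In the universal cover $\tilde N$, the fibers on the two sides of a plane
of $\tilde\Sigma$ are never parallel. The JSJ-pieces are the compactified
pieces and the twisted $I$-bundles around the Klein bottles.

\begin{Lemma}\label{rank}
The number of components of $\Sigma$, the number of tori in $\partial N$,
and the areas of the bases of the Seifert pieces are bounded.
\end{Lemma}

\begin{proof}
These quantities do not decrease in finite coverings, so we may assume that
$\Pi$ has rank at most $r$. A non-trivial element which stabilizes a lifted
piece and two of its boundary planes is a power of its fiber. It is then
not a power of the fiber of an adjacent lifted piece. Hence the action of
$\Pi$ on the JSJ-tree is 4-acylindrical. By \cite{We}, the number of edges
of a minimal reduced $k$-acylindrical splitting is bounded in terms of $k$
and the rank. This bounds the number of components of $\Sigma$. There are
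at most $b_1(N)\le r$ boundary tori.

Finally, $\Pi$ surjects onto the group of the closed orbifold obtained by
filling the punctures of a base. A cocompact Fuchsian group of genus $g$
with $k$ cone points has rank at least $2g+k-2$ \cite{PRZ}. Passing to the
orientation cover if needed, we get a bound on the genus and on the number
of cone points. The number of punctures is already bounded, hence so is the
area.
\end{proof}

Fix a Margulis constant for $\Hy^2$ and $\Hy^3$. In a hyperbolic piece let
$V$ be the union of the Margulis cusps and of the Margulis tubes of radius
greater than $R+3$. Let $V_s$ be the set of points of $V$ whose
\emph{depth}, that is, whose distance from $\partial V$, is greater than
$s$. The \emph{cusps} and \emph{tubes} of the piece are the components of
$V_3$. Points outside $V_3$ are at bounded distance from the thick part, so
their injectivity radius is bounded below.

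In a Seifert piece, the \emph{cusps} are the preimages of the open Margulis
cusps of the base. The \emph{tubes} are the preimages of the open discs of
radius $R$ about the cone points of order at least $n_0$. Here $n_0=n_0(R)$
is so large that these discs lie in the thin part. They are therefore
embedded cones, disjoint from each other and from the cusps.

Each cusp has \emph{standard curves}. In a Seifert piece there is one, the
regular fiber. In a hyperbolic piece there are two, forming a reduced basis
of the lattice of the cusp.

\subsection{Regions and straight maps}

Let $q:\inte\tilde N\to\BB$ collapse each lifted Seifert fiber to a point,
and each plane of $\tilde\Sigma$ to a point, called a \emph{node}. The
complement of the nodes is a disjoint union of \emph{blocks}, isometric to
$\Hy^3$ or $\Hy^2$. A node $p$ is a parabolic point of two blocks and
separates $\BB$ into two parts. Its basic neighborhoods consist of $p$ and
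an open horoball on each side. Let $B_p$ be the neighborhood given by the
two adjacent cusps. Let $P_p\cong\Z^2$ be the subgroup of $\Stab(p)$ which
preserves the sides; it has index two when $p$ comes from a Klein bottle.

Two points of $\BB$ are joined by a unique \emph{geodesic}: it passes
through the nodes which separate them, and it is a hyperbolic geodesic in
each block.

\begin{Definition}
A \emph{region} is an open set $C\subset\BB$ together with a group
$A\subset\Pi$, of one of the following kinds.
\begin{enumerate}
\item $C$ is the image of a lifted tube, and $A\cong\Z$ is its stabilizer.
\item $C=B_p$ and $A=P_p$.
\item $C$ is a \emph{star}, the union of a block $\Hy^2$ with the sets
$B_p$ for all its nodes, and $A$ is the subgroup of its stabilizer which
preserves the orientation of the fibers.
\end{enumerate}
We denote the region by the oriented 3-manifold $U=q^{-1}(C)/A$.
\end{Definition}

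The manifold $U$ is immersed in $N$ and has fundamental group $A$. It is an
open solid torus, a product $T^2\times\R$, or a copy of the fiber-orienting
cover $\hat Y$ of a Seifert piece $Y$. This cover has degree one or two. We
identify $H_1(U;\Z)$ with $H^2_c(U;\Z)$ by duality. We shall use two
properties of regions.

\begin{itemize}
\item[(R1)] Every geodesic meets $C$ in a connected set. This holds because
tubes, discs and horoballs are convex, and the blocks are arranged in a
tree.
\item[(R2)] $A$ has index at most two in $\Stab(C)$, and the distinct
translates of $C$ fall into at most two families of pairwise disjoint sets.
For stars, use a two-coloring of the tree of blocks.
\end{itemize}

A \emph{dual form} for $c\in H_1(U)$ is an $A$-invariant closed 2-form on
$C$, zero near the nodes, whose pull-back descends to a compactly supported
form on $U$ representing $c$. Its \emph{norm} is its supremum norm in the
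hyperbolic metrics of the blocks.

\begin{Lemma}\label{forms}
The core of a tube has a dual form of norm less than $1/\beta$. There is a
universal constant $\nu$ such that each standard curve on either side of a
node $p$ has a dual form of norm at most $\nu$, both in the region $B_p$
and in any star containing it.
\end{Lemma}

\begin{proof}
For a tube take $\chi(\rho)\sinh\rho\,d\rho\wedge d\theta$ in cylindrical
or polar coordinates, with $\chi$ supported in $[0,R)$ and with integral
one over the disc of radius $R$. This disc has area $2\pi(\cosh R-1)$, so
we can have $\sup|\chi|<1/\beta$. For the fiber of a Seifert piece take a
bump form of integral one in the cusp of the base, which has a definite
area.

Let $c$ be a standard curve of a hyperbolic cusp bounded by the flat torus
$F$. The constant 1-form $\eta_c$ representing $\Delta(c,\cdot)$ satisfies
\begin{equation}\label{eta}
|\eta_c|=\frac{\mathrm{length}(c)}{\mathrm{area}(F)}
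\le\frac{2}{\sqrt3\,\mathrm{sys}(F)},
\end{equation}
because the basis is reduced. The systole of $F$ has a universal lower
bound. Take $\pm d(\chi\eta_c)$, where $\chi$ goes from $0$ to $1$ between
the depths $4$ and $5$. For a star, add up the distinct $A$-translates of
the form, whose supports are disjoint.
\end{proof}

Choose equivariantly smaller basic neighborhoods $H_p\subset B_p$ which
miss the supports of these forms. Let $\tilde K\to K$ be the principal
$\Pi$-covering defined by $\phi$; it may be disconnected.

\begin{Lemma}\label{straighten}
There are a map $f:K\to\inte N$ inducing $\phi$, with equivariant lift
$\tilde f$, and an equivariant map $g:\tilde K\to\BB$, such that:
\begin{enumerate}
\item $g$ maps each edge monotonically onto a geodesic, is locally
Lipschitz away from the nodes, and gives each triangle area at most $\pi$,
counted with multiplicity;
\item for each $x\in\tilde K$, the points $q\tilde f(x)$ and $g(x)$ are
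equal or lie in the same $H_p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We work on one simplex from each orbit and use the Klein model of each
block. Send the vertices into blocks, and the edges to geodesics,
parametrized projectively in each block. A node lies on two sides of a
triangle or on none. In the first case join its two preimages by a chord,
and send the chord to the node. The chords are disjoint and cut the
triangle into convex polygons. The boundary of each polygon goes to the
closure of one block, and its image is a segment with at most one
exception. In the exceptional case it goes monotonically around a geodesic
triangle, possibly with ideal vertices. Extend over each polygon by coning
to a point in the relative interior of the segment or triangle. This gives
(1).

Subdivide $K$ so finely that every simplex meeting $g^{-1}(p)$ lies in
$g^{-1}(H_p)$. Over a block, $q$ is a homeomorphism or a line bundle, so
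$g$ lifts equivariantly on the simplices whose images miss the nodes.
Extend the lift over the other simplices inside the contractible sets
$q^{-1}(H_p)$.
\end{proof}

\subsection{Vanishing classes}

For a region $U$ put $O=g^{-1}(C)/A$. The set $C$ contains or misses each
$H_p$, so $O$ is the preimage of $U$ under the proper map
$\tilde K/A\to\tilde N/A$. It is open and relatively compact in
$\tilde K/A$, and we get a homomorphism
$$f^*:H_1(U;\Z)=H^2_c(U;\Z)\longrightarrow H^2_c(O;\Z).$$
We say that $\gamma\in H_1(U;\Z)$ \emph{vanishes} if $f^*\gamma$ has finite
order. This notion is equivariant under $\Pi$. A tube or a node region
contained in a star gives an open subset of the corresponding manifold $U$.
By extension by zero, its vanishing classes also vanish in the star.

\begin{Lemma}\label{matrix}
For each $k$ there is an integer $m(k)\ge1$ with the following property.
Let $\mathsf A$ be an integer matrix whose columns have $\ell^1$-norm at
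most $3$, with at most $k$ columns of norm $3$. Then:
\begin{enumerate}
\item the kernel of $\mathsf A$ is spanned over $\Q$ by integer vectors
with entries of absolute value at most $3^{k+2}$;
\item the non-zero invariant factors of $\mathsf A$ divide $m(k)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The kernel is spanned by vectors $z$ of minimal support. Keep only the
$l+1$ columns in the support of such a $z$. They have rank $l$; keep $l$
independent rows, of norms $\nu_1,\dots,\nu_l$. Each row has at least two
non-zero entries and $\sum\nu_i\le2(l+1)+k$, so $\sum(\nu_i-2)\le k+2$. A
row of norm two says $z_i=\pm z_j$. Use these rows to eliminate variables,
which does not increase the other norms. The remaining system has a line of
solutions. Cramer's rule gives a non-zero integer solution with entries
bounded by $\prod_{\nu_i\ge3}\nu_i\le\prod3^{\nu_i-2}\le3^{k+2}$.

(2) The cokernel of the columns of norm at most two is a direct sum of
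copies of $\Z$ and $\Z/2$, in which every basis vector becomes zero or a
generator of a summand. The other columns impose at most $k$ relations, of
length at most three, on at most $3k$ summands. So the cokernel of
$\mathsf A$ is a sum of copies of $\Z$ and $\Z/2$ and of a group from a
finite list depending only on $k$.
\end{proof}

We fix $m=m(4t)$ for the rest of the paper.

\begin{Proposition}\label{key}
Let $U$ be a region and $\gamma\in H_1(U;\Z)$.
\begin{enumerate}
\item If $\gamma$ vanishes, then $m f^*\gamma=0$.
\item If $\gamma$ does not vanish, there is a homomorphism
$u:H_1(U;\Z)\to\Z$ with $u(\gamma)\ne0$ which is zero on the vanishing
classes, and which satisfies $|u(c)|\le\beta\|\omega\|$ whenever $\omega$
is a dual form for $c$ given by Lemma \ref{forms}.
\end{enumerate}
In particular the core of every tube vanishes.
\end{Proposition}

\begin{proof}
By (R1), $O$ meets each open edge of $\tilde K/A$ in an interval or not at
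all. There are finitely many such intervals. Call the components of the
intersections of $O$ with the open triangles \emph{faces}. A face $D$ is a
connected orientable surface, so $H^2_c(D;\Z)=\Z$. The exact sequence of
$O$ and its intersection with the 1-skeleton presents $H^2_c(O;\Z)$ with one
generator for each face and one relation for each interval. The relation is
the signed sum of the adjacent faces. Faces adjacent to no interval split
off as free generators. Let $\mathsf A$ be the matrix with a row for each
interval and a column for each remaining face. A column has norm at most
three, with equality only if the face is adjacent to all three sides of its
triangle.

A triangle cannot contain two disjoint connected open sets which both reach
the interiors of all three sides, since $K_{3,3}$ is not planar. By (R2),
at most four faces over a given triangle of $K$ are therefore adjacent to
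three sides. So Lemma \ref{matrix} applies with $k=4t$. A matrix and its
transpose have the same invariant factors, and (1) follows.

Suppose that $f^*\gamma$ has infinite order. Lemma \ref{matrix} gives a
locally finite integral cycle $z=\sum z_DD$ with $|z_D|\le3^{4t+2}$ and
$\langle f^*\gamma,z\rangle\ne0$. Put $u(c)=\langle f^*c,z\rangle$. By (R2)
the projection $O\to K$ is at most four-to-one. Since $\omega$ is zero on
the sets $H_p$, Lemma \ref{straighten} gives
$$|u(c)|=\Big|\sum_Dz_D\int_Dg^*\omega\Big|
\le3^{4t+2}\cdot4\pi t\,\|\omega\|=\beta\|\omega\|.$$
This proves (2). If the core $\gamma$ of a tube did not vanish, we would
get $0<|u(\gamma)|<1$.
\end{proof}

The statement about tubes is essentially the drilling theorem of \cite{AL}.

\section{Toral extensions}\label{extensions}

\begin{Definition}\label{toral}
Let $W$ be a finite disjoint union of compact Seifert manifolds with
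oriented fibers, and let $i:W\to\inte N_0$ be an immersion. Let $E\to W$ be
the principal circle bundle, with a section $\sigma$ over $\partial W$,
whose relative Euler class on each component is dual to $m$ times the
regular fiber. The \emph{toral extension} of $N_0$ along $W$ is the space
$X\to N_0$ whose fiber over $x$ is
$$\prod_{w\in i^{-1}(x)}E_w .$$
To define the topology, extend $i$, $E$ and $\sigma$ over an outer collar
of $\partial W$. Near the fiber over $x$, the space $X$ is the subspace of
the fiber product of the local copies of $E$ in which a coordinate equals
$\sigma$ whenever its base point is outside $W$.
\end{Definition}

Suppose that $W$ is an embedded solid torus with the product fibration.
Then $E$ is homotopy equivalent to a 2-torus, and $\sigma$ becomes the
$m$-fold covering along the meridian. Thus the toral extension along a
tubular neighborhood of a link is homotopy equivalent to the Dehn
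extension, compatibly with the projections up to homotopy.

\begin{Lemma}\label{lift}
Let $U_1,\dots,U_k$ be regions, not necessarily distinct, each with a
Seifert fibration whose regular fiber vanishes. Let $N_0\subset N$ be a
compact submanifold containing their images. Suppose that $f$ is homotopic
to a map $f'$ into $N_0\cup\Theta$, where $\Theta$ is a finite graph
meeting $N_0$ in finitely many boundary points. Suppose also that the
images of the $U_j$ have the same preimages under $f$ and $f'$, and that
$f=f'$ there. Then $\phi$ is carried by the toral extension $X$ of $N_0$
along any sufficiently large compact cores $W_j\subset U_j$.
\end{Lemma}

\begin{proof}
Let $\gamma_j$ be the fiber of $U_j$. Take the circle bundle over $U_j$,
with a section $\sigma$ near infinity, whose Euler class is
$m\gamma_j\in H^2_c(U_j;\Z)$. By Proposition \ref{key}(1), its pull-back to
$O_j$ has a section equal to $\sigma$ outside a compact set. Choose $W_j$
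so that its interior contains the image of this set. Since $O_j$ is the
fiber product of $K$ and $U_j$ over $N$, these sections define a lift of
$f'$ to $X\cup\Theta$.

The group of the component of $X\cup\Theta$ containing the image is a free
product of groups $\pi_1X_i$ and of a free group. By the theorems of Kurosh
and Grushko, the image of $G$ in it is a free product of at most $r$
factors. Each factor is infinite cyclic or lies in a conjugate
$a(\pi_1X_i)a^{-1}$. Assign one generator of $F_r$ to each factor, and send
it to a generator of the factor or to $a$, respectively. This gives the
required factorization.
\end{proof}

\section{Finiteness of JSJ-pieces}\label{secpieces}

In this section we prove Theorem \ref{pieces}. If $\pi_1N$ is virtually
solvable, then $N$ is a ball, a solid torus, an $I$-bundle over the torus
or the Klein bottle, or a closed Euclidean, $Nil$ or $Sol$ manifold. Apart
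from $Nil$, these have at most two JSJ-pieces, taken from a finite list,
and we put $N_0=N$ and $L=\emptyset$. So we may use Section \ref{straight}.
The submanifold $N_0$ will contain $\Sigma$, the Seifert pieces and all the
cusps. The proof has three steps.

\medskip\noindent{\bf Step 1.} \emph{The Seifert pieces.}

In a Seifert piece let $L$ consist of the cores of the tubes. By Lemma
\ref{rank}, the exterior fibers over an orbifold with bounded genus and a
bounded number of boundary components and cone points. The cone orders are
less than $n_0$. There are finitely many such orbifolds. Over each of them
there are finitely many Seifert manifolds which have non-empty boundary, or
which are closed with Euler number zero. So, unless $N$ is a closed $\SLt$
manifold, the exterior has finitely many types as a fibered manifold.

\medskip\noindent{\bf Step 2.} \emph{Deforming the map in a hyperbolic
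piece $Y$.}

The construction of Breslin \cite{Br} gives, for each $\epsilon>0$, a
geodesic triangulation of a neighborhood of the $\epsilon$-thick part of a
complete hyperbolic 3-manifold by small tetrahedra which are bilipschitz to
the standard one, with a constant depending only on $\epsilon$. The
injectivity radius is bounded below outside $V_3$. We may therefore assume
that $Y\setminus V_2$ is triangulated, and that the tetrahedra which meet
it have diameter less than $1/2$ and bounded bilipschitz constant. They
miss the closure of $V_3$, and the area of $f$ in them is at most $\pi t$.

We apply the deformation of Federer and Fleming \cite{FF}. In each of these
tetrahedra, project $f$ radially to the boundary from an interior point
outside the image. Averaging over the center shows that it can be chosen so
that the area is multiplied by a bounded factor. Now consider the triangles
which meet $Y\setminus V_2$. Each has a definite area, so only a bounded
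number of them lie entirely in the image. Let $Z$ be their union. In each
of the others, project the map to the boundary from a point which it
misses. This is continuous because the two adjacent open tetrahedra have
been emptied.

The part of the image in $Y$ now lies in the union of $V_2$, of $Z$, and of
finitely many edges.

\medskip\noindent{\bf Step 3.} \emph{Constructing $N_0$ in $Y$.}

Choose $s\in(1,2)$ so that $\partial V_s$ is transverse to these triangles
and edges. Let $V^*$ be the union of the components of $\overline{V_s}$
which are cusps or meet $Z$. In $\Hy^3$ the lifts of the components of
$V_s$ are convex and at distance at least two from each other. So a lifted
triangle meets at most one of them, and it does so in a convex set. With
Lemma \ref{rank}, this shows that $V^*$ has a bounded number of components.
It also shows that $Z\setminus V_s$ has a cell decomposition of bounded
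size, in which $Z\cap\partial V^*$ is a subgraph of bounded length.

By (\ref{eta}) and the coarea formula, each standard curve of a cusp has a
straight representative on $\partial V^*$ which meets this graph in a
bounded number of points. A graph of bounded size on a torus extends, after
subdivision, to a triangulation of bounded size. So the polyhedron
$$(Z\setminus V_s)\cup\partial V^*$$
has a triangulation of bounded size, with the tori and the standard curves
as subcomplexes. Let $Q$ be a thin regular neighborhood of it in
$Y\setminus\inte V^*$. Such a neighborhood is determined by the embeddings
of the vertex links in spheres or discs, for which there are finitely many
possibilities. We record the conclusion.

\begin{Claim}\label{hyperbolic}
The manifold $Q$, together with the tori $\partial V^*$ and the standard
curves on them, has finitely many homeomorphism types.
\end{Claim}

Put $N_0\cap Y=Q\cup V^*$, and let $L\cap Y$ consist of the cores of the
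solid tori in $V^*$. The exterior of $L$ in $N_0$ meets the JSJ-piece in a
copy of $Q$. Together with Step 1 and Lemma \ref{rank}, this proves (1) and
bounds the number of JSJ-pieces.

The other components of $\overline{V_s}$ are solid tori disjoint from
$N_0$, and the edges meet their boundaries in finitely many points.
Deformation retract each of them onto a graph containing these points. The
resulting map $f'$ has its image in the union of $N_0$ and a finite graph.
The deformations have not changed the map over the Seifert pieces, over
$\Sigma$ and the cusps, or over the tubes around $L$. The components of $L$
vanish by Proposition \ref{key}, so Lemma \ref{lift} gives (2). \qed

\section{Finiteness of gluing}\label{secgluing}

In this section we prove Theorem \ref{gluing}. A Dehn extension depends
only on the exterior of $L$ and on the classes of the meridians modulo $m$.
So Theorem \ref{pieces} settles the case where $N$ has no JSJ-torus, except
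for $Nil$ and $\SLt$, which we treat in Step 4. Until then $\pi_1N$ is not
virtually solvable and $\Sigma\ne\emptyset$. We keep $N_0$, $L$ and $f'$
from Section \ref{secpieces}.

\medskip\noindent{\bf Step 1.} \emph{Constructing the extension.}

For a node $p$ let $D_p\subset P_p$ be the group of vanishing classes of
the region $B_p$. It is a direct summand, invariant under $\Stab(p)$. Call
a Seifert piece \emph{loose} if its regular fiber $h$ vanishes in its star.
Let $X$ be the toral extension of $N_0$ along large cores of the following
regions:
\begin{itemize}
\item the tubes around $L$;
\item for one node $p$ in each orbit, and for each element $\gamma_j$ of a
basis of $D_p$, a copy of the region $B_p$ fibered by the slope $\gamma_j$;
\item the star of each loose piece.
\end{itemize}
By Lemma \ref{lift}, $X$ carries $\phi$. We choose the cores
$W_p\cong T^2\times I$ of the node regions equivariantly, and we let the
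core of a star end at the outer boundaries of the adjacent $W_p$.

Cut $N_0$ along the images of the tori $\partial W_p$. For a piece $Y$, let
$Y^e$ be the Dehn extension of the corresponding part of $N_0$. Then $X$ is
homotopy equivalent to a graph of spaces with two kinds of vertices.

(a) A piece $Y$ gives a space $X_Y$. If $Y$ is not loose, $X_Y=Y^e$. If $Y$
is loose with orientable base, $X_Y=Y^e\times S^1$. If $Y$ is loose with
non-orientable base,
$$X_Y=(\hat Y^e\times S^1\times S^1)\,/\,
(y,\theta,\theta')\sim(\bar y,\theta',\theta),$$
where $y\mapsto\bar y$ is the deck involution. Each boundary torus $T$ of
$Y$ facing $\Sigma$ gives an edge space. It is a torus with group
$H_1(T)\oplus\Lambda_Y$, where $\Lambda_Y$ is free abelian on the zero, one
or two added circles.

(b) A component of $\Sigma$, with node $p$, gives an aspherical space with
group $\Gamma_p=\Lambda_p\rtimes\Stab(p)$. Here $\Lambda_p$ is free abelian
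on all the circles lying over the plane $q^{-1}(p)$. The group $P_p$ acts
trivially on it. For a Klein bottle, the other elements exchange the
circles in pairs.

These descriptions use trivializations, which we choose as follows. The
bundle for $\gamma_j$ has a trivialization over $W_p$ which agrees with
$\sigma$ on one boundary torus and differs from it by
$m\Delta(\gamma_j,\cdot)$ on the other. We use the same side for all $j$,
and call the latter torus \emph{preferred}; if $D_p=0$ we prefer either
side. A Klein bottle is faced by a single torus, which is preferred.
Likewise the bundle over the star of a loose piece $Y$ is trivial, relative
to $\sigma$, except for a clutching by $m\Delta(h,\cdot)$ along one lift of
one boundary torus $T_Y$ facing $\Sigma$.

So the edge homomorphism
$a_T:H_1(T)\oplus\Lambda_Y\to P_p\oplus\Lambda_p\subset\Gamma_p$ is the
inclusion on $\Lambda_Y$. With suitable orientations of the circles, it is
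given on $H_1(T)$ by
\begin{equation}\label{edge}
a_T(c)=g_T(c)+m\sum_j\Delta(\gamma_j,c)\,s_j+m\,\Delta(h,c)\,s_Y .
\end{equation}
Here $g_T:H_1(T)\to P_p$ is the gluing isomorphism of $N$, the $\gamma_j$
are viewed on $T$, and $s_j$ and $s_Y$ are the circles of the clutched
bundles. The sum occurs only if $T$ is preferred, and the last term only if
$T=T_Y$. The spaces $X_Y$, the groups $\Gamma_p$ and the maps $a_T$
determine the homotopy type of $X$.

\medskip\noindent{\bf Step 2.} \emph{Changes of gluing which the extension
does not see.}

\begin{Lemma}\label{moves}
The following changes preserve the homotopy type of the graph of spaces.
\begin{enumerate}
\item On a preferred torus, replace $g_T$ in (\ref{edge}) by $g_T\tau$,
where $\tau$ is an automorphism of the form
$\tau(c)=c+m\sum_j\Delta(\gamma_j,c)v_j$ with $v_j\in H_1(T)$.
\item For a loose piece $Y$ and $T=T_Y$, replace $a_T$ by $a_T\tau$, where
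$\tau(c)=c+m\Delta(h,c)h$ and $\tau$ is the identity on $\Lambda_Y$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $\alpha$ be the automorphism of $\Gamma_p$ which sends $s_j$ to
$s_j+g_T(v_j)$ and fixes $\Stab(p)$ and the circles of the pieces. For a
Klein bottle it is defined on the partner of $s_j$ by equivariance. Then
$\alpha a_T$ is the new edge homomorphism. For a torus, the image of the
edge homomorphism on the other side does not involve the $s_j$, so $\alpha$
fixes it.

(2) The circle action along the fibers of $\hat Y$ induces one on
$\hat Y^e$, and we choose it so that the deck involution reverses it.
Define a homeomorphism $\psi$ of $X_Y$ by
$$\psi(y,\theta)=(\theta\cdot y,\theta)\qquad\text{or}\qquad
\psi(y,\theta,\theta')=((\theta-\theta')\cdot y,\theta,\theta'),$$
according to whether the base is orientable, where $\theta$ is the
coordinate of $s_Y$. On the edge group of a boundary torus $T'$ it fixes
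$H_1(T')$ and sends each added circle $s$ to $s\pm h$.

On each adjacent group $\Gamma_p$ define $\alpha$ by sending each such
circle $s$ to $s\pm a_{T'}(h)$, with the same sign, and by equivariance in
the case of a Klein bottle. Let it fix $\Stab(p)$ and all other circles. By
(\ref{edge}), $a_{T'}(h)$ involves no circle of $Y$, so $\alpha$ is an
automorphism. Formula (\ref{edge}) gives $\alpha a_{T'}=a_{T'}\psi_*$ for
$T'\ne T$, and $\alpha a_T=a_T\tau\psi_*$. Moreover $\alpha$ fixes the
images of the edge groups of the other pieces. Hence $\psi$ and the
automorphisms $\alpha$ give a homotopy equivalence.
\end{proof}

\noindent{\bf Step 3.} \emph{Bounding the rest of the gluing.}

For one node $p$ in each orbit we choose an ordered set of primitive
elements of $P_p$, called the \emph{marking}.
\begin{itemize}
\item If $D_p=0$, it consists of two independent standard curves, taken
from the two sides, and including the fiber of each Seifert side. This is
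possible because adjacent fibers are not parallel.
\item If $D_p$ has rank one, it consists of $\gamma_1$.
\item If $D_p$ has rank two, it is empty.
\end{itemize}
We transport the marking to the adjacent boundary tori.

\begin{Claim}\label{intersections}
The intersection numbers of the marking with the standard curves on both
sides of $p$ are bounded.
\end{Claim}

\begin{proof}
If $D_p=0$, Proposition \ref{key} gives a non-zero $u_1:P_p\to\Z$. Applied
to a generator of $\ker u_1$, it gives a second homomorphism $u_2$. The map
$(u_1,u_2):P_p\to\Z^2$ is injective, and its coordinates are bounded by
$\beta\nu$ on the standard curves. So any two standard curves satisfy
$|\Delta(c,c')|\le2\beta^2\nu^2$.

If $D_p$ has rank one, we get a non-zero $u$ with $u(\gamma_1)=0$. It is an
integer multiple of $\Delta(\gamma_1,\cdot)$, so
$|\Delta(\gamma_1,c)|\le\beta\nu$ for each standard curve $c$.
\end{proof}

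\begin{Claim}\label{marked}
The marked groups of the Klein bottles of $\Sigma$ have finitely many
types. After changes as in Lemma \ref{moves}(2) and their inverses, so do
the marked spaces $Y^e$, up to homeomorphisms which preserve the fibers in
the Seifert case.
\end{Claim}

\begin{proof}
For a Klein bottle write
$\Stab(p)=\langle x,y\mid xyx^{-1}=y^{-1}\rangle$. Conjugation by $x$ acts
on $P_p$ as $\iota=\mathrm{diag}(1,-1)$ in the basis $(x^2,y)$, and it
exchanges the standard curves of the two sides. If $D_p=0$ and $c=(a,b)$ is
in the marking, then $|\Delta(c,\iota c)|=2|ab|$ is bounded. As $c$ is
primitive, this leaves finitely many possibilities. If $D_p$ has rank one,
$\gamma_1$ is a primitive eigenvector of $\iota$.

For a hyperbolic piece the assertion follows from Claims \ref{hyperbolic}
and \ref{intersections}, since the standard curves of a cusp form a basis.

Let $Y$ be a Seifert piece. Without markings, $Y^e$ has finitely many types
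by Section \ref{secpieces}. On each boundary torus at most one marking
curve differs from $\pm h$, and its intersection number with $h$ is
bounded. So there are finitely many markings up to Dehn twists along $h$ on
the boundary tori. A twist of $Y^e$ along a vertical annulus transfers one
such Dehn twist from one boundary torus to another. So only the total
number of twists remains to be controlled.

This number can be reduced to zero if some boundary torus has no marking
curve other than $\pm h$; this includes a torus of $\partial N$. If $Y$ is
loose, it can be reduced modulo $m$ by Lemma \ref{moves}(2).

In the remaining case $Y$ is not loose. Then $L\cap Y$ is empty, because
$h$ is a multiple of the core of any tube in $Y$. Each boundary torus of
$\hat Y$ carries a lifted marking curve $c_i$ with
$a_i=\Delta(c_i,h)\ne0$. In $H_1(\hat Y;\Q)$ we have
$$\sum_i\frac{c_i}{a_i}=e\,h,$$
where $e$ is, up to sign, the Euler number of the filling of $\hat Y$ along
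the $c_i$. Changing the total number of twists by $k$ changes $e$ by $k$
times the degree of $\hat Y\to Y$, up to sign. So it is enough to bound
$e$. Proposition \ref{key}, applied to $h$ in the star, gives $u$ with
$|u(h)|\ge1$. Each $c_i$ is a standard curve or a vanishing class, so
$|u(c_i)|\le\beta\nu$. Hence $|e|$ is at most $\beta\nu$ times the number
of boundary tori of $\hat Y$, which is bounded.
\end{proof}

By Lemma \ref{rank} and Claim \ref{marked}, our graphs of spaces fall into
finitely many classes, in each of which the following data are constant:
the graph, the loose pieces, the ranks of the $D_p$, the choices of tori
and signs in (\ref{edge}), the marked spaces $Y^e$, and the marked Klein
bottle groups. For a torus of $\Sigma$, identify $P_p$ with the homology of
the side which is not preferred. When $D_p$ has rank two, a change of the
basis $\gamma_1,\gamma_2$ amounts to a linear change of $s_1,s_2$. So two
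members of a class differ only in the isomorphisms $g_T$ on the preferred
tori.

Subdivide each class according to these isomorphisms modulo $m$. Two
members of a subclass differ by automorphisms $\tau$ which fix the markings
and are congruent to the identity modulo $m$. If $D_p=0$, then $\tau$ is
the identity. If $D_p$ has rank one, $\tau-\mathrm{id}$ kills $\gamma_1$,
so it factors through $\Delta(\gamma_1,\cdot)$. If $D_p$ has rank two, the
functions $\Delta(\gamma_j,\cdot)$ form a basis of $H^1(T;\Z)$. In each
case $\tau$ has the form required in Lemma \ref{moves}(1). So all members
of a subclass are homotopy equivalent.

\medskip\noindent{\bf Step 4.} \emph{The geometries $Nil$ and $\SLt$.}

Put $N_0=N$. For $\SLt$ take $f$ and $L$ as before. For $Nil$, where there
are finitely many base orbifolds, take any $f$ inducing $\phi$ and
$L=\emptyset$. The fiber $h$ has finite order in $H_1(\hat N)=H^2(\hat N)$,
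so $f^*h$ has finite order. It lies in the cohomology of a covering of $K$
with at most $2t$ triangles, so $mf^*h=0$ by Lemma \ref{matrix}. As in
Lemma \ref{lift}, $f$ lifts to the toral extension $X$ along $\hat N$ and
the tubes around $L$.

Split $N$ along a torus $T$ into a fibered neighborhood $S$ of a regular
fiber and its complement $Y$, and put the clutching on $T$. Then $X$ is
described as in Step 1, with $Y$ loose and with $\pi_1S\oplus\Lambda_Y$ in
place of $\Gamma_p$. The space $Y^e$ has finitely many types. The map
$H_1(T)\to\pi_1S$ is determined by the meridian of $S$, which is unique up
to twists along $h$. The proof of Lemma \ref{moves}(2) applies without
change and reduces the number of twists modulo $m$. This completes the
proof of Theorem \ref{gluing}. \qed

\section{Non-zero degree and arbitrary targets}\label{applications}

\noindent{\bf Proof of Corollary \ref{degree}.}
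Let $z\in H_3(G;\Q)$ satisfy $\phi_*z=d[N]$ with $d\ne0$. The image of
$\phi$ has finite index, since an infinite covering of $N$ has no third
homology. For a $\Q\Pi$-module $\mathcal V$ and $x\in H^2(N;\mathcal V)$ we
have $\phi_*(\phi^*x\cap z)=d\,x\cap[N]$. By duality $\phi^*$ is injective,
and so is the composite
\begin{equation}\label{injective}
H^2(N;\mathcal V)\longrightarrow H^2(G;\mathcal V)\longrightarrow
H^2(K;\mathcal V).
\end{equation}

Suppose first that $\Pi$ is not virtually solvable. For a region $U$ take
$\mathcal V=\Q[\Pi/A]$. Then (\ref{injective}) is the map
$H^2_c(\tilde N/A;\Q)\to H^2_c(\tilde K/A;\Q)$. The inclusion
$U\subset\tilde N/A$ induces an isomorphism on $H_1$, hence on $H^2_c$. So
only classes of finite order vanish. Therefore $L$ is empty, every $D_p$ is
zero and no piece is loose, which means that $X=N_0$.

Since $N_0$ carries $\phi$, the group of some component of $N_0$ has
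non-zero third rational homology. This component has a closed aspherical
prime summand. The punctured summand embeds in the irreducible manifold
$N$, so the summand is $N$. Thus $\Pi$ is a Grushko factor of the group of
a component of a member of $\XX(G)$. There are finitely many such factors,
and $\Pi$ determines $N$.

There are six closed Euclidean manifolds, so only $Sol$ remains. Here we
follow the idea of \cite{BBW}. Let $N$ be a torus bundle, and let
$\mathcal V=\Q[s^{\pm1}]$ be given by the fibration. Then
$H^2(N;\mathcal V)\cong H_1(T^2;\Q)$, with $s^{\pm1}$ acting by the
monodromy. By (\ref{injective}), the characteristic polynomial of the
monodromy divides the order of the torsion submodule of
$H^2(K;\mathcal V)$. So it divides a non-zero minor of the coboundary
matrix. This minor is an integral Laurent polynomial whose coefficients
have $\ell^1$-norm at most $3^t$, so its roots have modulus at most $3^t$.
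Hence the trace of the monodromy is bounded, which leaves finitely many
Anosov conjugacy classes.

Otherwise $N$ is the union of two twisted $I$-bundles, glued by a matrix
$\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$ in the bases
$(x^2,y)$, with $ae-bc=\pm1$ and $abce\ne0$. It is doubly covered by a
torus bundle of trace $\pm2(ae+bc)$. The previous paragraph, applied to the
subgroups of index at most two in $G$, bounds this trace. This bounds $ae$
and $bc$, hence all four entries. \qed

\medskip\noindent{\bf Proof of Corollary \ref{all}.}
We reduce to prime targets by an argument of Delzant \cite{De}. The prime
decomposition gives an action of $\pi_1N$ on a tree with trivial edge
stabilizers. Map the universal cover of $K$ equivariantly to this tree, so
that the preimages of the midpoints of the edges meet each triangle in
disjoint chords, as in Lemma \ref{straighten}. These chords form a graph in
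$K$. Collapse each component of this graph to a point.

The homomorphism factors through the resulting quotient of $G$. This
quotient is the free product of a free group and of the groups of the parts
into which the collapsed points cut the complex. Each of the latter maps
into a conjugate of the group of a prime summand. The parts are made of
bigons and of at most $t$ triangles. Eliminating the relators of length at
most two shows that each of their groups is a free product of copies of
$\Z$ and $\Z/2$ and of a finitely presented group from a finite list. By
Grushko's theorem there are at most $r$ non-trivial factors in all.

So it suffices to treat a homomorphism from one of finitely many finitely
presented groups $G'$ to the group of a prime manifold. If the image is
finite, cyclic or a closed $Sol$ manifold group, it has a metabelian
subgroup of index at most $120$. The homomorphism then factors through
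$G'/H''$, where $H$ is the intersection of the subgroups of index at most
$120$ in $G'$. Otherwise the prime manifold is aspherical, and we apply
Theorem \ref{gluing} to an aspherical compact core of the covering given by
the image. \qed

\medskip
Agol and Liu showed that the denominator $m$ cannot always be taken to be
one in their factorization \cite[Section 2.1]{AL}. We end by showing why
tori of higher dimension appear in Theorem \ref{gluing}.

\begin{Example}\label{example}
Let $E$ and $E'$ be hyperbolic knot exteriors with peripheral groups $P$
and $P'$, and let
$$G=\pi_1E*_P(P\times P')*_{P'}\pi_1E'.$$
Each isomorphism $g:P\to P'$ gives a closed manifold $N_g=E\cup_gE'$ and an
epimorphism $\phi_g:G\to\pi_1N_g$, whose kernel is normally generated by
the elements $(c,-gc)$. There are infinitely many manifolds $N_g$, and none
of their groups contains $\Z^3$.

Suppose that $\phi_g$ factors through a finitely presented torsion-free
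group $\Gamma$ which does not contain $\Z^3$. The image of $P\times P'$ in
$\Gamma$ is free abelian of rank at most two and maps onto $\Z^2$, so it
injects into $\pi_1N_g$. Hence $G\to\Gamma$ kills the elements $(c,-gc)$,
and $\Gamma\to\pi_1N_g$ has a section. By Corollary \ref{degree}, a given
$\Gamma$ can do this for only finitely many $N_g$. So any finite family of
finitely presented torsion-free groups through which all the $\phi_g$
factor has a member containing $\Z^3$.
\end{Example}

\end{document}
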